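\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Oh}{\hat{\mathcal O}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\diffh}{\widehat{\rm Diff}({\mathbb C}^{N},0)}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Sing}{Sing}

\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]

\begin{document}

\title[Multiplicity estimates at singular points]{Multiplicity estimates at singular points of algebraic differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{MSC class. Primary: 11J81, 34M25; Secondary: 32S65, 37F75, 13H15}
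\thanks{Keywords: multiplicity estimate, D-property, invariant curve, formal diffeomorphism}
\maketitle

\section*{Abstract}
We prove that a non-zero polynomial expression in differentially algebraic power series vanishes to order at most a constant times the dimension of the space of all expressions of the same degrees. This bound is optimal up to the constant. At singular points of the equation it was known under Nesterenko's D-property. We show that this property can fail, and that it is never needed. We also obtain the analogous estimate for invariant curves of rational maps at fixed points where the map is locally invertible.

The proofs rest on a uniform bound for the contact between an invariant formal curve and the invariant varieties that do not contain it. The bound comes from the Zariski-closure and the Jordan decomposition in the group of formal diffeomorphisms.

\section{Introduction}
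This paper concerns the order of vanishing of polynomials along solutions of algebraic differential equations. Given $f_1,\ldots,f_m \in \C[[z]]$ and $d \in \Z_{\geq 0}^{m}$, consider the vector space
\[ {\mathcal E}_d(f) = \{ P(f_1,\ldots,f_m) : P \in \C[y_1,\ldots,y_m], \ \deg_{y_i} P \leq d_i \text{ for all } i \}. \]
By linear algebra it has a non-zero element of order at least $\dim {\mathcal E}_d(f) -1$. A {\it multiplicity estimate} asserts that no non-zero element does much better. Such estimates are a basic step in transcendence proofs. A well-known instance is the estimate for the Eisenstein series behind Nesterenko's proof of the algebraic independence of $\pi$, $e^{\pi}$ and $\Gamma(1/4)$ \cite{Nes96}.

Suppose that $f=(f_1,\ldots,f_m)$ solves a system
\begin{equation}
\label{equ:sys}
A_0(z,y) \, y_i' = A_i(z,y), \qquad 1 \leq i \leq m,
\end{equation}
where the $A_i$ are polynomials and $A_0(z,f(z)) \not\equiv 0$. Its graph is an invariant curve of the vector field $\xi = A_0 \partial_z + \sum A_i \partial_{y_i}$. At non-singular points, bounds that are polynomial in the degree go back to Brownawell and Masser \cite{BM}, and Nesterenko found the right exponent.
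\begin{teo}[\cite{Nes89}]
\label{teo:n1}
Let $f$ be a holomorphic solution of (\ref{equ:sys}) with $A_0(0,f(0)) \neq 0$. Suppose that $z,f_1,\ldots,f_m$ are algebraically independent. Then there is $C>0$ such that every non-zero polynomial $P$ satisfies
\begin{equation}
\label{equ:nes}
\ord P(z,f(z)) \leq C (\deg_z P +1)(\deg_y P+1)^{m}.
\end{equation}
\end{teo}
Many functions of arithmetic interest, modular forms among them, are expanded at a singular point of their equation. There other invariant varieties can meet the graph of $f$, and differentiation gives no information along them. Nesterenko dealt with this through a hypothesis. The solution $f$ has the {\it D-property} if there is $\chi>0$ such that every non-zero $\xi$-invariant prime ideal of $\C[z,y]$ contains a polynomial $P$ with $\ord P(z,f(z)) \leq \chi$.
\begin{teo}[{\cite{Nes96}, \cite[Chapter 10]{NP}}]
\label{teo:n2}
Inequality (\ref{equ:nes}) holds for every holomorphic solution of (\ref{equ:sys}) that has the D-property.
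\end{teo}
The D-property is known for algebraically independent solutions of linear systems, and for particular non-linear systems whose invariant ideals can be described, such as Ramanujan's \cite[Chapter 10]{NP}. Later work has kept a hypothesis of this kind. Binyamini improved the constant and replaced degrees with Newton polytopes, under the D-property \cite{Bin}. Zorin's general estimates for derivations and endomorphisms assume a condition on the stable ideals \cite{Zor}. Fonseca's generalization of the algebraic independence theorem of \cite{Nes96} to integral curves of vector fields takes the estimate itself as a hypothesis \cite{Fon}. As far as we know, it has remained open whether (\ref{equ:nes}) holds at an arbitrary singular point.

Our main theorem gives a positive answer. A power series is {\it differentially algebraic} if it satisfies a non-trivial polynomial equation in $z$ and finitely many of its derivatives.
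\begin{teo}
\label{teo:main}
Let $f_1,\ldots,f_m \in \C[[z]]$ be differentially algebraic. There is $C>0$ such that
\[ \ord g \leq C \dim {\mathcal E}_d(f) \]
for all $d \in \Z_{\geq 0}^{m}$ and all $g \in {\mathcal E}_d(f) \setminus \{0\}$.
\end{teo}
The series may be divergent or algebraically dependent, and the field that they generate need not be closed under differentiation. Applying the theorem to $z,f_1,\ldots,f_m$ we obtain the following.
\begin{cor}
\label{cor:nes}
Inequality (\ref{equ:nes}) holds for every formal solution $f$ of (\ref{equ:sys}) and every polynomial $P$ with $P(z,f(z)) \not\equiv 0$.
\end{cor}
This cannot be proved by verifying the D-property. In section \ref{sec:ex} we give a solution with algebraically independent components, built from Eisenstein series, for which that property is false.

There is a parallel statement for iteration. We write $\ord_\gamma P$ for the order of the restriction of $P$ to a smooth formal curve $\gamma$.
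\begin{teo}
\label{teo:map}
Let $F$ be a rational self-map of $\C^N$ that is regular at $0$, fixes $0$ and has invertible differential there. Let $\gamma$ be a smooth $F$-invariant formal curve through $0$ on which $F$ has infinite order, and let $n$ be the dimension of its Zariski-closure. There is $C>0$ such that
\[ \ord_\gamma P \leq C (\deg P+1)^{n} \]
for every polynomial $P$ that does not vanish on $\gamma$.
\end{teo}
For example, the theorem covers the solutions of non-linear systems $y(qz)=R(z,y(z))$, where $q \in \C^*$ is not a root of unity and the rational map $R$ is regular at $(0,y(0))$ with $\partial R/\partial y$ invertible.

Both results come from a local statement. Let $\Oh$ be the ring of formal power series in $N$ variables, $\mm$ its maximal ideal and $I_\gamma$ the ideal of $\gamma$.
\begin{defi}
\label{def:sep}
An ideal $I$ of $\Oh$ is {\it $\kappa$-separated} from $\gamma$ if, in the ring $\Oh/I$, the image of $\mm^{\kappa}$ is contained in the integral closure of the image of $I_\gamma$.
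\end{defi}
For convergent data this means that $\mathrm{dist}(x,\gamma) \geq c|x|^{\kappa}$ for some $c>0$ and all small $x$ in the zero set of $I$.
\begin{teo}
\label{teo:sep}
Let $\gamma$ be a smooth formal curve through $0 \in \C^N$.
\begin{enumerate}
\item Let $\xi$ be a formal vector field that vanishes at $0$, is tangent to $\gamma$ and is not identically zero along $\gamma$. There is $\kappa$ such that every $\xi$-invariant ideal $I \not\subset I_\gamma$ is $\kappa$-separated from $\gamma$.
\item Let $G$ be a group of formal diffeomorphisms that preserves $\gamma$ and induces an infinite group on it. There is $\kappa$ such that every ideal $I \not\subset I_\gamma$ that is invariant by some finite index subgroup of $G$ is $\kappa$-separated from $\gamma$.
\end{enumerate}
\end{teo}
The D-property asks for an inclusion $\mm^{\chi} \subset I_\gamma + I$. So Theorem \ref{teo:sep} says that it always holds up to integral closure. This is enough, because Samuel multiplicities do not change under integral closure.

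Our approach follows Rib\'{o}n's treatment \cite{Rib} of the uniform intersection theorems of Arnold, Seigal--Yakovenko and Binyamini. He replaces a group of formal diffeomorphisms with its Zariski-closure, a projective limit of algebraic matrix groups that is closed under Jordan decomposition, and he derives uniform bounds from it. In his setting a variety moves in an orbit of the group. In ours it ranges over all the invariant varieties, and the principle is used in two ways:
\begin{itemize}
\item An invariant ideal is invariant by the whole Zariski-closure. This reduces groups to vector fields.
\item An invariant ideal is invariant by the semisimple and nilpotent parts of a vector field. In a thin tube around $\gamma$, repeated use of this fact removes the irregular terms of $\xi$ one at a time. What is left is a linear contraction towards $\gamma$.
\end{itemize}
The passage from Theorem \ref{teo:sep} to the global estimates adapts known methods. The descent on dimension by means of a polynomial of minimal degree and its derivatives is Nesterenko's. The use of Samuel multiplicities to measure contact with a trajectory is taken from \cite{Bin}. Iterates take the place of derivatives in Nishioka's work on Mahler functions \cite{Nis} and in \cite{Zor}. We give the whole argument, since none of these versions applies as stated.

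\section{Invariant ideals}
\label{sec:pre}
This section collects the known facts that we need.

\subsection{Zariski-closure}
The group $\diffh$ of formal diffeomorphisms acts on the finite dimensional spaces $\mm/\mm^{k+1}$. Given a subgroup $G$, let $G_k$ be the Zariski-closure of its image in $\mathrm{GL}(\mm/\mm^{k+1})$.
\begin{defi}
The {\it Zariski-closure} $\overline{G}$ of $G$ consists of the formal diffeomorphisms whose action on $\mm/\mm^{k+1}$ belongs to $G_k$ for all $k$. Its {\it Lie algebra} ${\mathfrak g}$ consists of the formal vector fields $\xi$ vanishing at $0$ such that $\exp(\tau\xi) \in \overline{G}$ for all $\tau \in \C$.
\end{defi}
\begin{pro}[{\cite{MR}, \cite[Section 2]{Rib}}]
\label{pro:clo}
The set $\exp({\mathfrak g})$ generates a normal subgroup $\overline{G}_0$ of finite index in $\overline{G}$. If $H$ has finite index in $G$ then $\overline{H}$ contains $\overline{G}_0$.
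\end{pro}
\begin{lem}
\label{lem:lie}
An ideal $I \subset \mm$ that is invariant by a finite index subgroup $H$ of $G$ is invariant by every $\xi \in {\mathfrak g}$.
\end{lem}
\begin{proof}
The stabilizer of the subspace $(I+\mm^{k+1})/\mm^{k+1}$ is algebraic, so it contains $H_k$. By Proposition \ref{pro:clo} this subspace is invariant by $\exp(\tau \xi)$ for all $\tau$, and hence by $\xi$. Finally $I = \bigcap_k (I+\mm^{k+1})$.
\end{proof}

\subsection{Jordan decomposition}
The semisimple and nilpotent parts of an endomorphism of a finite dimensional complex vector space are polynomials in it. Therefore a subspace that is invariant by a locally finite endomorphism is invariant by both parts. It is also the sum of its intersections with the generalized eigenspaces.

Given a square matrix $M$ and variables $v=(v_1,\ldots,v_r)$, let $\Lambda_M$ be the derivation of $\C[v]$ such that $\Lambda_M v = Mv$. It is locally finite, and it is semisimple if $M$ is diagonal. Commuting matrices give commuting derivations. The eigenvalues of $\Lambda_M$ on forms of degree $j$ are the sums of $j$ eigenvalues of $M$.

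For linear differential systems we use the formal normal form of Hukuhara, Turrittin and Levelt.
\begin{teo}[{cf. \cite[Chapter 3]{PS}}]
\label{teo:tur}
Let $A_1(t)$ be an $r \times r$ matrix over $\C((t))$. There are $e \geq 1$ and $T \in \mathrm{GL}(r,\C((s)))$ such that $A(s)= e A_1(s^e)$ satisfies
\begin{equation}
\label{equ:tur}
A T - s \frac{dT}{ds} = T (D+B), \qquad D = \sum_{j=1}^{k} D_j s^{-j},
\end{equation}
where $k \geq 0$, the matrices $D_j$ are constant and diagonal, and $B$ is constant and commutes with all of them.
\end{teo}
Multiplying $T$ by a power of $s$ only adds a scalar matrix to $B$. So we may assume that $T^{-1}$ has entries in $\C[[s]]$.

\subsection{Integral closure}
Our reference is \cite{HS}. Integral dependence on an ideal passes to quotient rings. It can be tested modulo the minimal primes, and also in an integral extension of the ring. An ideal of finite colength in a local ring has the same Samuel multiplicity as its integral closure.
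\begin{teo}[{Rees, cf. \cite[Chapter 10]{HS}}]
\label{teo:rees}
Let ${\mathfrak b}$ be a proper ideal of a noetherian ring $R$ that contains a non-zero-divisor. There are finitely many discrete valuations $\nu_i$ of rank one, each defined on the fraction field of the quotient of $R$ by a minimal prime, non-negative on $R$ and positive on ${\mathfrak b}$, with the following property. An element $x \in R$ is integral over ${\mathfrak b}^j$ if and only if $\nu_i(x) \geq j \nu_i({\mathfrak b})$ for all $i$.
\end{teo}
We also recall that, in a noetherian ${\mathbb Q}$-algebra, the minimal primes of an ideal invariant by a derivation are invariant \cite{Sei}.

\section{Separation from an invariant curve}
\label{sec:sep}
Our goal in this section is Theorem \ref{teo:sep}. The idea is to look at an invariant variety in the thinnest tube around $\gamma$ that it meets. After rescaling the tube, the variety leaves a non-empty trace on the special fibre, and the trace avoids the centre. But if the tube is thin enough, the trace is invariant by a linear contraction, so it has to contain the centre.

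\subsection{Removing the irregular terms}
Fix $b \geq 1$ and put $\cA = \C[v][[\sigma]]$ and $s=\sigma^b$. We extend each $\Lambda_M$ to $\cA$ coefficientwise. An ideal $J$ of $\cA$ is {\it saturated} if $\sigma g \in J$ implies $g \in J$. We write $J_0$ for its image in $\cA/\sigma \cA = \C[v]$.
\begin{lem}
\label{lem:split}
Let $M_0,\ldots,M_k$ be commuting matrices, with $M_0,\ldots,M_{k-1}$ diagonal. Let $J$ be a saturated ideal such that
\[ \Big( \sum_{i=0}^{k} s^i \Lambda_{M_i} \Big) J \subset J + s^k \sigma \cA. \]
Then $J_0$ is invariant by $\Lambda_{M_k}$.
\end{lem}
\begin{proof}
Put $\Delta_j = \sum_{i=j}^{k} s^{i-j} \Lambda_{M_i}$. We show by induction that
\[ \Delta_j J \subset J + s^{k-j}\sigma \cA \qquad (0 \leq j \leq k). \]
The case $j=0$ is the hypothesis and the case $j=k$ is the conclusion.

Assume the inclusion for some $j<k$. The operator $\Delta_j$ acts on $\cA/s^{k-j}\sigma \cA$ and preserves the image of $J$. It is locally finite over $\C$, since it does not raise the degree in $v$. In the sum $\Delta_j = \Lambda_{M_j} + s \Delta_{j+1}$ the first term is semisimple, the second is nilpotent, and they commute. So this is the Jordan decomposition, and $s\Delta_{j+1}$ preserves the image of $J$.

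Hence for $g \in J$ there is $h \in \cA$ such that $s(\Delta_{j+1} g - s^{k-j-1}\sigma h) \in J$. As $J$ is saturated, we can cancel the factor $s$.
\end{proof}

\subsection{Vector fields}
\begin{proof}[Proof of Theorem \ref{teo:sep} (1)]
Choose formal coordinates $(t,u)$, with $u=(u_1,\ldots,u_{N-1})$, such that $I_\gamma=(u)$. Write
\[ \xi = \alpha(t,u) \partial_t + \beta(t,u) \cdot \partial_u, \qquad \beta(t,u) \equiv \beta_1(t) u \mod (u)^2. \]
By hypothesis $\alpha(t,0) \not\equiv 0$. We apply Theorem \ref{teo:tur} to the matrix $A_1 = t \beta_1(t)/\alpha(t,0)$ and keep its notation, with $t=s^e$ and $T^{-1}$ defined over $\C[[s]]$.

We will find an integer $\lambda_0 \geq 1$, depending only on these data, such that $\kappa=\lambda_0$ works. The minimal primes of $I$ are invariant and are not contained in $I_\gamma$, so we may suppose that $I$ is prime. If $t \in I$ then $\mm$ and $I_\gamma$ agree modulo $I$. So we also suppose $t \notin I$.

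\smallskip
{\it The critical radius.} Let $S=\C[[s,u]]$ and $R=S/IS$. The ring $R$ is finite and free over $\Oh/I$, and $s$ is not a zero-divisor in it. Let ${\mathfrak b} \subset (u)R$ be the ideal generated by the entries of $w=T^{-1}u$. Since $I \not\subset (u)$, the ideal $(u)R$ contains a power of $s$. Since $u=Tw$, so does ${\mathfrak b}$. Thus the valuations of Theorem \ref{teo:rees} satisfy $0<\nu_i(s)<\infty$, and we can define a positive rational number
\[ \lambda = \frac{a}{b} = \max_i \frac{\nu_i({\mathfrak b})}{\nu_i(s)}. \]

If $\lambda \leq \lambda_0$ then $s^{\lambda_0}$ is integral over ${\mathfrak b}$. It follows that $t^{\lambda_0}$ is integral over $(u)$ in $R$, and hence in $\Oh/I$. As $\mm^{\lambda_0} \subset (t^{\lambda_0},u)$, the ideal $I$ is $\lambda_0$-separated. It remains to obtain a contradiction when $\lambda$ is large. Below, $c$ stands for constants that depend only on $\xi$ and $T$, and $O(s^\mu)$ stands for elements of $\cA[1/\sigma]$ of order at least $b\mu$ in $\sigma$.

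\smallskip
{\it The tube.} Let $\varphi : S \to \cA$ be the substitution
\[ s \mapsto \sigma^b, \qquad u \mapsto \sigma^a \, T(\sigma^b) \, v. \]
We have $\varphi(u) = O(s^{\lambda-c})$, so $\varphi$ is well defined for $\lambda>c$. Notice that $\varphi(w)=\sigma^a v$. Let $J= \cA \cap \varphi(I)\cA[1/\sigma]$. This is a saturated ideal, and $J_0$ has the following two properties.

First, $J_0$ {\it contains a polynomial with constant term $1$.} Indeed $s^a$ is integral over ${\mathfrak b}^b$, so $IS$ contains an element
\[ s^{a\ell} + \sum_{i=1}^{\ell} g_i s^{a(\ell-i)}, \qquad g_i \in (w)^{bi}. \]
Since $\varphi(g_i) \in s^{ai} (v) \cA$, it suffices to apply $\varphi$ and to divide by $s^{a\ell}$.

Second, $1 \notin J_0$. To see this, take a valuation $\nu=\nu_i$ that attains the maximum and normalize it by $\nu(s)=1$. Then $\nu(w_j) \geq \lambda$ and $\nu(u_j) \geq \lambda - c>0$ for all $j$. Extend $\nu$ to a finite field extension that contains a root $\sigma$ of $\sigma^b=s$, and let ${\mathcal V}$ be the completed valuation ring. Sending $v$ to $w/\sigma^a$ defines a continuous homomorphism $\psi : \cA \to {\mathcal V}$. The composition $\psi \circ \varphi$ is the natural map $S \to {\mathcal V}$, because both maps are continuous and they agree on $s$ and $u$. Hence $\psi(J)=0$. If $1 \in J_0$ then $J$ contains an element $1+\sigma g$. This is a unit of $\cA$, which is absurd.

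\smallskip
{\it Invariance of the trace.} For $\lambda>c$ we have
\[ \varphi(\alpha) = \alpha(t,0)\big(1+O(s^{\lambda-c})\big), \]
so $\varphi(\alpha)$ is invertible in $\cA[1/\sigma]$. Moreover
\[ \frac{e t \, \varphi(\beta)}{\varphi(\alpha)} = A \varphi(u) + \eta, \qquad \eta = O(s^{2\lambda-c}). \]
Let $\delta$ be the continuous derivation of $\cA[1/\sigma]$ given by
\[ \delta \sigma = \frac{\sigma}{b}, \qquad \delta v = (D+B-\lambda) v + \sigma^{-a} T^{-1} \eta. \]
By (\ref{equ:tur}), the identity
\[ \delta (\varphi(g)) = \frac{et}{\varphi(\alpha)} \, \varphi(\xi g) \]
holds for $g=t$ and $g=u_j$. By continuity it holds for all $g \in \Oh$. So $\delta$ preserves $\varphi(I)\cA[1/\sigma]$.

The last term of $\delta v$ is $O(s^{\lambda-c})$, and it belongs to $\sigma \cA$ for $\lambda>c$. Therefore $s^k\delta$ preserves $\cA$ and $J$. Modulo $s^k\sigma \cA$ it coincides with $\sum_{i=0}^k s^i \Lambda_{M_i}$, where $M_i = D_{k-i}$ for $i<k$ and $M_k = B-\lambda$. By Lemma \ref{lem:split}, the ideal $J_0$ is invariant by $\Lambda_{B-\lambda}$.

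\smallskip
Now fix $\lambda_0$ greater than the above constants and than the real parts of the eigenvalues of $B$, and suppose $\lambda>\lambda_0$. All the eigenvalues of $\Lambda_{B-\lambda}$ on forms of positive degree have negative real part. So the component of a polynomial in the generalized kernel is its constant term. It follows that $J_0$ contains the constant term of each of its elements. This contradicts the two properties of $J_0$.
\end{proof}

\subsection{Groups}
\begin{proof}[Proof of Theorem \ref{teo:sep} (2)]
By Lemma \ref{lem:lie}, the elements of the Lie algebra ${\mathfrak g}$ of $\overline{G}$ are tangent to $\gamma$. If all of them vanished along $\gamma$, then $\overline{G}_0$ would act trivially on $\Oh/I_\gamma$. By Proposition \ref{pro:clo}, the group induced by $G$ on $\gamma$ would then be finite. So some $\xi \in {\mathfrak g}$ satisfies the hypotheses of part (1). Every ideal in the statement is $\xi$-invariant by Lemma \ref{lem:lie}.
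\end{proof}

\section{A solution without the D-property}
\label{sec:ex}
Let $E=(E_2,E_4,E_6)$ be the normalized Eisenstein series, viewed as functions of $q=e^{2\pi i\tau}$ or of $\tau$. With $\theta = q \, d/dq$ they satisfy Ramanujan's system
\[ \theta E_2 = \frac{E_2^2-E_4}{12}, \quad \theta E_4 = \frac{E_2E_4-E_6}{3}, \quad \theta E_6 = \frac{E_2E_6-E_4^2}{2}. \]
For every $\mu \in \C^*$, the six functions $(E(q),E(\mu q))$ solve the system formed by two copies of these equations.
\begin{pro}
\label{pro:ex}
Let $0<|\mu|<1$. The seven functions $q$, $E(q)$, $E(\mu q)$ are algebraically independent, and the solution $(E(q),E(\mu q))$ does not have the D-property.
\end{pro}
\begin{proof}
For $g \in \mathrm{SL}(2,\Z)$ with bottom row $(c,d)$, and $j=c\tau+d$, we have
\begin{equation}
\label{equ:mod}
E(g\tau) = \Big( j^2 E_2(\tau) + \frac{6cj}{\pi i}, \ j^4E_4(\tau), \ j^6E_6(\tau) \Big).
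\end{equation}

We begin with a variant of a theorem of Mahler \cite{Mah}: there is no non-trivial relation $P(\tau;E(\tau))=0$ whose coefficients are holomorphic near the closed upper half plane. Suppose there is one, and let $P_w$ be its part of highest weight $w$, where $E_k$ has weight $k$.

Fix $x \in {\mathbb R}$. Choose matrices $g$ with first column $(a,c)$ such that $c \to \infty$, $a/c \to x$ and $d/c$ has a limit $y$. Multiplying them on the right by a translation changes $y$ by any given integer. We have $g\tau \to x$. Evaluating the relation at $g\tau$ and dividing by $j^w$, we get in the limit
\[ P_w\Big(x; E_2(\tau) + \frac{6}{\pi i(\tau+y)}, E_4(\tau),E_6(\tau)\Big)=0. \]
This holds for infinitely many $y$, and $E_4,E_6$ are algebraically independent. So the coefficients of $P_w$ vanish at every real $x$, a contradiction.

In particular $q$ and $E(q)$ are algebraically independent, and hence so are $q$ and $E(\mu q)$. The latter four functions are holomorphic near the closed upper half plane. A second application of the claim gives the first assertion.

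Now let $\ell$ be a prime number and $0<b<\ell$. Let $g_b \in \mathrm{SL}(2,{\mathbb Q})$ be the translation by $b/\ell$, and let ${\mathfrak p}_b$ be the ideal of polynomial relations between $E(\tau)$ and $E(g_b\tau)$. It is prime, and it is invariant because these functions solve our system. It is non-zero because $E_4(g_b\tau)/E_4(\tau)$ is a modular function for a subgroup of finite index, and so is algebraic over $\C(E_4,E_6)$.

We claim that ${\mathfrak p}_b$ does not depend on $b$. The integer matrices $\ell g_b$ and $\ell g_{b'}$ have the same elementary divisors. So the set of $g \in \mathrm{SL}(2,\Z)$ such that $g_b g = g' g_{b'}$ for some $g' \in \mathrm{SL}(2,\Z)$ is non-empty. It is a coset of a finite index subgroup, hence Zariski dense in $\mathrm{SL}(2,\C)$. For such a pair, the numbers $c$ and $j$ of $g$ at $\tau$ agree with those of $g'$ at $g_{b'}\tau$.

Evaluate a relation $P \in {\mathfrak p}_b$ at $g\tau$ and apply (\ref{equ:mod}) to both triples. The result is an identity between $E(\tau)$ and $E(g_{b'}\tau)$ that is polynomial in $(c,d)$. By density it holds for $(c,d)=(0,1)$, which says that $P \in {\mathfrak p}_{b'}$.

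Finally, for $P \in {\mathfrak p}_1$ write $P(E(q),E(\omega q)) = \sum_k p_k(\omega)q^k$. The polynomial $p_k$ has degree at most $k$, and by the claim it vanishes at the $\ell-1$ primitive roots of unity of order $\ell$. So $p_k=0$ for $k<\ell-1$. Thus every element of the invariant prime ideal ${\mathfrak p}_1[q]$ has order at least $\ell-1$ along our solution, and $\ell$ is arbitrary.
\end{proof}
\begin{rem}
Theorem \ref{teo:n2} does not apply to this solution. Corollary \ref{cor:nes} gives
\[ \ord P(q,E(q),E(\mu q)) \leq C(\deg_q P+1)(\deg_y P+1)^6 \]
for every non-zero polynomial $P$.
\end{rem}

\section{Multiplicity estimates}
\label{sec:est}
Let $\gamma$ be a smooth formal curve through $0 \in \C^N$. Let $X$ be its Zariski-closure, an irreducible variety of dimension $n$. For $d \in \Z_{\geq 1}^N$, let $R_d \subset \C[X]$ be the image of the space of polynomials with $\deg_{y_i} \leq d_i$ for all $i$. Non-zero elements of $\C[X]$ have finite order along $\gamma$.

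We treat two cases at once.
\begin{itemize}
\item[(a)] We are given a polynomial vector field $\xi$ that vanishes at $0$, is tangent to $\gamma$ and is not identically zero along $\gamma$.
\item[(b)] We are given a map $F$ as in Theorem \ref{teo:map}. In this case we only consider multidegrees with $d_1=\cdots=d_N$.
\end{itemize}
\begin{teo}
\label{teo:est}
In both cases there is $C>0$ such that $\ord_\gamma P \leq C \dim R_d$ for all $d$ and all $P \in R_d \setminus \{0\}$.
\end{teo}

\subsection{Degrees}
Given an irreducible subvariety $V \subset X$, let $\deg_d V$ be the degree of its closure in $({\mathbb P}^1)^N$ with respect to the very ample line bundle ${\mathcal O}(d)$. It is non-decreasing in $d$ and satisfies $\deg_{kd} V = k^{\dim V}\deg_d V$. It is at least the multiplicity $\mult_0 V$ of $V$ at the origin. We write ${\bf 1}=(1,\ldots,1)$.
\begin{lem}
\label{lem:deg}
The following properties hold.
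\begin{enumerate}
\item The restriction of $R_d$ to $V$ has dimension at most $\deg_d V + \dim V$.
\item $\deg_d X \leq \deg_{\bf 1} X \cdot \dim R_d$.
\item Let $J \subset \C[X]$ be an ideal generated by elements of $R_d$, and let $W_i$ be the components of codimension $r$ in $X$ of its zero set. Let $\ell_i$ be the length of ${\mathcal O}_{X,W_i}/J$ if $W_i \not\subset \Sing X$, and $\ell_i=1$ otherwise. Then $\sum_i \ell_i \deg_d W_i \leq \deg_d X$.
\end{enumerate}
\end{lem}
\begin{proof}
The degree of a projective variety exceeds its codimension in its linear span. This gives (1).

For (2), let $h_i$ be the hyperplane class of the $i$-th factor, so that $h_i^2=0$. Then
\[ \deg_d X = n! \sum_{|K|=n} \Big(\overline{X} \cdot \prod_{i \in K} h_i\Big) \prod_{i \in K} d_i. \]
If the intersection number indexed by $K$ is non-zero, the functions $y_i$ with $i \in K$ are algebraically independent on $X$. In that case $\prod_{i \in K} d_i \leq \dim R_d$.

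For (3), cut $X$ successively with $r$ general linear combinations $g_1,\ldots,g_r$ of the generators. At each step discard the components that contain no $W_i$. Before the last step, no remaining component lies in the zero set of $J$. So the intersections are proper, and the total degree never increases. Every $W_i$ occurs in the final cycle. If ${\mathcal O}_{X,W_i}$ is regular, its coefficient is the length of ${\mathcal O}_{X,W_i}/(g_1,\ldots,g_r)$, which is at least $\ell_i$.
\end{proof}

\subsection{Contact with the curve}
Let $V \subsetneq X$ be irreducible with $0 \in V$, and let $I(V)$ be its ideal. Since $V$ does not contain $\gamma$, the number
\[ m(V) = \min \{ \ord_\gamma P : P \in I(V) \} \]
is finite, and
\begin{equation}
\label{equ:m}
I_\gamma + I(V)\Oh = I_\gamma + \mm^{m(V)}.
\end{equation}
\begin{defi}
The {\it contact} $e(V)$ is the Samuel multiplicity of the image of $I_\gamma$ in $\Oh/I(V)\Oh$. We put $e(V)=0$ if $0 \notin V$, and we extend $e$ linearly to cycles. In particular $e(\{0\})=1$.
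\end{defi}
For a polynomial $Q$ that does not vanish on $V$, we write $V \cdot Q$ for the cycle that it cuts on $V$.
\begin{lem}
\label{lem:cut}
\begin{enumerate}
\item If $\dim V \geq 1$, $Q$ does not vanish on $V$ and $\ord_\gamma Q \geq m(V)$, then $e(V) \leq e(V \cdot Q)$.
\item If $P \in \C[X]$ is non-zero, then $\ord_\gamma P \leq e(X \cdot P)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let ${\mathfrak a}$ be an ideal of finite colength in a noetherian local ring $A$, and let $Q \in {\mathfrak a}$ be a non-zero-divisor. Comparing lengths in the exact sequence
\[ A/{\mathfrak a}^{k-1} \stackrel{Q}{\longrightarrow} A/{\mathfrak a}^k \longrightarrow A/({\mathfrak a}^k+(Q)) \longrightarrow 0 \]
gives $e({\mathfrak a},A) \leq e({\mathfrak a},A/(Q))$. In the situation of (1), equation (\ref{equ:m}) shows that $Q$ belongs to the image of $I_\gamma$ in the completed local ring of $V$. So (1) follows from this inequality and the additivity of multiplicities.

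For (2) we may assume $\ord_\gamma P \geq 1$. Take the completed local ring $A$ of $X$ and ${\mathfrak a}=I_\gamma+(P)$. The same inequality gives $e({\mathfrak a},A) \leq e(X \cdot P)$.

Now $n$ general linear combinations $g_1,\ldots,g_n$ of $P$ and of generators of $I_\gamma$ generate a reduction of ${\mathfrak a}$. After a linear change we may assume $g_1,\ldots,g_{n-1} \in I_\gamma$. The ring $A$ is equidimensional, so $I_\gamma A$ is a minimal prime of $(g_1,\ldots,g_{n-1})$, of height $n-1$. The associativity formula \cite[(24.7)]{Nag} reads
\[ e({\mathfrak a},A) = \sum_{\mathfrak q} e((g_1,\ldots,g_{n-1}),A_{\mathfrak q}) \, e((g_n),A/{\mathfrak q}), \]
where ${\mathfrak q}$ runs over such primes. The term ${\mathfrak q}=I_\gamma A$ is at least $\ord_\gamma g_n \geq \ord_\gamma P$.
\end{proof}

Fix $\kappa$ as in Theorem \ref{teo:sep}, applied to $\xi$ in case (a) and to $\langle F \rangle$ in case (b). We increase it so that all non-zero elements of the finite dimensional space $R_{\bf 1}$ have order at most $\kappa$ along $\gamma$.
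\begin{defi}
An irreducible variety $V \subsetneq X$ through $0$ is {\it close} if $I(V)\Oh$ is not $\kappa$-separated from $\gamma$.
\end{defi}
If $V$ is close then $m(V)>\kappa$, by (\ref{equ:m}). If $V$ is not close, comparing the integral closure of $I_\gamma$ with $\mm^\kappa$ gives
\begin{equation}
\label{equ:far}
e(V) \leq \kappa^n \mult_0 V \leq \kappa^n \deg_d V.
\end{equation}
If $V \subset W \subsetneq X$ with $W$ irreducible, then $m(W) \geq m(V)$, and $W$ is close whenever $V$ is.

In case (b) we write $F(W)$ for the Zariski-closure of the image of $W$. It is an irreducible subvariety of $X$ of the same dimension as $W$, and its formal germ at $0$ contains the image of the germ of $W$. So $m(F(W)) \geq m(W)$, and $F(W)$ is close whenever $W$ is.
\begin{lem}
\label{lem:inv}
Let $W$ be close. In case (a), $W$ is not $\xi$-invariant and is not contained in $\Sing X$. In case (b), $F^j(W) \neq W$ for all $j \geq 1$.
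\end{lem}
\begin{proof}
In case (a) the first assertion is Theorem \ref{teo:sep}. The vector field $\xi$ is tangent to $X$, so its local flow preserves each component of $\Sing X$. Hence no such component is close, and neither is any of its subvarieties.

In case (b), if $F^j(W)=W$ then the automorphism of $\Oh$ induced by $F^j$ maps $I(W)\Oh$ into itself. It is onto this ideal because $\Oh$ is noetherian, so Theorem \ref{teo:sep} applies.
\end{proof}

\subsection{Cutting a close variety}
The next proposition is the step at which the D-property enters in Nesterenko's method.
\begin{pro}
\label{pro:q}
There is an integer $c \geq 1$ with the following property. If $V$ is close and some non-zero element of $R_d$ vanishes on $V$, then there is $Q \in R_{cd}$ such that $\ord_\gamma Q \geq m(V)$ and $Q$ does not vanish on $V$.
\end{pro}
\begin{proof}
Let $\cW$ be the set of close varieties $W$ with $m(W) \geq m(V)$. It is stable under passing to larger irreducible proper subvarieties of $X$. In case (b) it is also stable under $F$.

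Put $d^{(j)} = \lceil d/2^j \rceil$, componentwise. The space $R_{d^{(j)}}$ has a non-zero element of order at least $m(V)$ for $j=0$. It has none for large $j$, because then $d^{(j)}={\bf 1}$ and $m(V)>\kappa$. Take the last $j$ for which it has such an element $U$, and put $\delta=d^{(j+1)}$. Then $\delta \leq d$ and $U \in R_{2\delta}$.

No non-zero element of $R_\delta$ vanishes on a member $W$ of $\cW$. By Lemma \ref{lem:deg} (1) we get $\dim R_\delta \leq n \deg_\delta W$. By Lemma \ref{lem:deg} (2),
\begin{equation}
\label{equ:big}
\deg_\delta X \leq n \deg_{\bf 1} X \cdot \deg_\delta W \qquad \text{for all } W \in \cW.
\end{equation}

In case (a) put $U_i=\xi^i U$. In case (b) write $F^i$ with a common denominator $H_i$ such that $H_i(0) \neq 0$, and put $U_i = H_i^{2N\delta_1} \cdot (U \circ F^i)$. In both cases $\ord_\gamma U_i \geq m(V)$; in case (a) this uses $\xi(0)=0$. Moreover $U_0,\ldots,U_k \in R_{c(k)\delta}$ for an integer $c(k)$ that depends only on $k$ and on $\xi$ or $F$. So it suffices to show that some $U_i$ with bounded index does not vanish on $V$.

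Let $J_k=(U_0,\ldots,U_k)$ and let $Z_k \subsetneq X$ be its zero set. If $V \subset Z_k$, let $r(k)$ be the least codimension of a member of $\cW$ contained in $Z_k$. We have $1 \leq r(k) \leq n$, and $r$ is non-decreasing. The members of $\cW$ of codimension $r(k)$ in $Z_k$ are components of $Z_k$. By (\ref{equ:big}) and Lemma \ref{lem:deg} (3), applied with the multidegree $c(k)\delta$, the sum of their weights $\ell_i$ is at most
\[ \ell(k) = n \deg_{\bf 1} X \cdot c(k)^n. \]

We claim that $V \subset Z_{k+\ell(k)}$ implies $r(k+\ell(k))>r(k)$. Write $\ell=\ell(k)$, and suppose that $Z_{k+\ell}$ contains some $W \in \cW$ of codimension $r(k)$.

In case (a), $W \not\subset \Sing X$ by Lemma \ref{lem:inv}. So ${\mathcal O}_{X,W}/J_k$ has length at most $\ell$. Given $g \in I(W)$, there is therefore $h \notin I(W)$ with $hg^\ell \in J_k$. Then $\xi^\ell(hg^\ell) \in J_{k+\ell} \subset I(W)$. Since
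\[ \xi^\ell(hg^\ell) \equiv \ell! \, h \, (\xi g)^\ell \mod I(W), \]
we obtain $\xi g \in I(W)$. Thus $W$ is invariant, against Lemma \ref{lem:inv}.

In case (b), the $\ell+1$ varieties $W,F(W),\ldots,F^\ell(W)$ belong to $\cW$, have codimension $r(k)$ and lie in $Z_k$. There are at most $\ell$ such varieties, so two of them coincide. This again contradicts Lemma \ref{lem:inv}, and the claim is proved.

Define $k_0=0$ and $k_{i+1}=k_i+\ell(k_i)$. If $V \subset Z_{k_n}$, the claim gives $r(k_n) \geq n+1$, which is impossible. So we can take $Q=U_i$ for some $i \leq k_n$, and $c=c(k_n)$.
\end{proof}

\subsection{Proof of the estimates}
\begin{proof}[Proof of Theorem \ref{teo:est}]
Let $P \in R_d \setminus \{0\}$. We show by induction on $j$ that
\[ e(V) \leq \kappa^n c^j \deg_d V \]
for every irreducible $V \subset X$ of dimension $j$ on which $P$ vanishes. We may assume $0 \in V$. If $V$ is not close, which includes the case $j=0$, this follows from (\ref{equ:far}).

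If $V$ is close, take $Q \in R_{cd}$ as in Proposition \ref{pro:q}. The components of $V \cdot Q$ have dimension $j-1$, and $P$ vanishes on them. By B\'{e}zout's theorem, the degree $\deg_d$ of this cycle is at most $c \deg_d V$. Lemma \ref{lem:cut} (1) and the induction hypothesis give
\[ e(V) \leq e(V \cdot Q) \leq \kappa^n c^{j-1} \cdot c \deg_d V. \]

The cycle $X \cdot P$ has degree at most $\deg_d X$. By Lemmas \ref{lem:cut} (2) and \ref{lem:deg} (2) we conclude that
\[ \ord_\gamma P \leq e(X \cdot P) \leq \kappa^n c^{n-1} \deg_{\bf 1} X \cdot \dim R_d. \qedhere \]
\end{proof}
\begin{proof}[Proof of Theorem \ref{teo:main}]
The field generated over $\C$ by $z$ and by all the derivatives of $f_1,\ldots,f_m$ is finitely generated and closed under differentiation. Choose generators $g_1=z,g_2,\ldots,g_N \in \C[[z]]$ that include the $f_i$. Subtracting constants does not change the spaces ${\mathcal E}_d(f)$, so we may assume $g_i(0)=0$.

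The series $g_i$ parametrize a smooth formal curve $\gamma$. Write $g_i' = A_i(g)/A_0(g)$ with polynomials $A_i$ and $A_0(g) \not\equiv 0$. Then $\xi = y_1 \sum_{i=1}^N A_i \partial_{y_i}$ is a vector field as in case (a).

Given $d \in \Z_{\geq 0}^m$, define $d' \in \Z_{\geq 1}^N$ by giving the degree $\max(d_i,1)$ to the variable of $f_i$ and the degree $1$ to the remaining variables. Then $R_{d'}$ contains ${\mathcal E}_d(f)$. It is contained in the span of the products of ${\mathcal E}_d(f)$ with the $2^N$ square-free monomials in the $g_i$. So $\dim R_{d'} \leq 2^N \dim {\mathcal E}_d(f)$, and Theorem \ref{teo:est} gives the result.
\end{proof}
\begin{proof}[Proof of Theorem \ref{teo:map}]
Apply case (b) of Theorem \ref{teo:est} with $d=(\deg P+1){\bf 1}$. By Lemma \ref{lem:deg} (1), we have $\dim R_d \leq (\deg P+1)^n \deg_{\bf 1} X + n$.
\end{proof}

Theorem \ref{teo:main} limits how sparse a differentially algebraic series can be. The following may be compared with the gap theorem of Lipshitz and Rubel \cite{LR}.
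\begin{cor}
\label{cor:gap}
Let $f=\sum_{k \geq 1} a_k z^{n_k}$, where $a_k \neq 0$ and $n_1<n_2<\cdots$. If $f$ satisfies an algebraic differential equation of order $r$ over $\C(z)$, then $n_k = O(k^{r+1})$.
\end{cor}
\begin{proof}
Let $\theta = z\, d/dz$. The field $\C(f,\theta f,\theta^2f,\ldots)$ has transcendence degree at most $r+1$. It is generated by finitely many series $g_i=\theta^i f$, with $g_0=f$. Write $\theta g_i = A_i(g)/H(g)$ with polynomials $A_i$ and $H$. By induction, $H(g)^{2j}\theta^j f$ is a polynomial in $g$ of degree $O(j+1)$. Hence
\[ H(g)^{2k} \, (\theta-n_1)\cdots(\theta-n_{k-1}) f \]
is a polynomial in $g$ of degree $O(k)$. It is non-zero and has order at least $n_k$. The polynomials in $g$ of degree $O(k)$ span a space of dimension $O(k^{r+1})$, so Theorem \ref{teo:main} applies.
\end{proof}
\begin{rem}
Consider a Zariski dense formal curve $\phi$ in an $n$-dimensional variety, satisfying $q\,d\phi/dq = \xi \circ \phi$ for an algebraic vector field $\xi$. Its affine coordinates are differentially algebraic. By Theorem \ref{teo:main}, non-zero regular functions of degree $d$ have order $O(d^n)$ along $\phi$. This estimate is the strong density hypothesis of \cite{Fon}, so for such curves that hypothesis reduces to Zariski density.
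\end{rem}
\begin{rem}
The constant in Theorem \ref{teo:main} cannot be bounded in terms of the order and the degree of the equations, as the solution $z^k$ of $zy'=ky$ shows. In our proof the dependence on the coefficients enters through $\kappa$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Bin} G. Binyamini, {\it Multiplicity estimates, analytic cycles and Newton polytopes}, arXiv preprint, 2014.

\bibitem{BM} W. D. Brownawell and D. W. Masser, {\it Multiplicity estimates for analytic functions. I}, J. Reine Angew. Math. 314 (1980), 200--216.

\bibitem{Fon} T. J. Fonseca, {\it Algebraic independence for values of integral curves}, Algebra Number Theory 13 (2019), 643--694.

\bibitem{HS} C. Huneke and I. Swanson, {\it Integral closure of ideals, rings, and modules}, London Math. Soc. Lecture Note Series 336, Cambridge University Press, 2006.

\bibitem{LR} L. Lipshitz and L. A. Rubel, {\it A gap theorem for power series solutions of algebraic differential equations}, Amer. J. Math. 108 (1986), 1193--1213.

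\bibitem{Mah} K. Mahler, {\it On algebraic differential equations satisfied by automorphic functions}, J. Austral. Math. Soc. 10 (1969), 445--450.

\bibitem{MR} M. Martelo and J. Rib\'{o}n, {\it Derived length of solvable groups of local diffeomorphisms}, Math. Ann. 358 (2014), 701--728.

\bibitem{Nag} M. Nagata, {\it Local rings}, Interscience, 1962.

\bibitem{Nes89} Yu. V. Nesterenko, {\it Estimates for the number of zeros of functions of certain classes}, Acta Arith. 53 (1989), 29--46.

\bibitem{Nes96} Yu. V. Nesterenko, {\it Modular functions and transcendence questions}, Sb. Math. 187 (1996), 1319--1348.

\bibitem{NP} Yu. V. Nesterenko and P. Philippon (eds.), {\it Introduction to algebraic independence theory}, Lecture Notes in Math. 1752, Springer, 2001.

\bibitem{Nis} K. Nishioka, {\it On an estimate for the orders of zeros of Mahler type functions}, Acta Arith. 56 (1990), 249--256.

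\bibitem{PS} M. van der Put and M. F. Singer, {\it Galois theory of linear differential equations}, Grundlehren Math. Wiss. 328, Springer, 2003.

\bibitem{Rib} J. Rib\'{o}n, {\it Finite dimensional groups of local diffeomorphisms}, Israel J. Math. 227 (2018), 289--329.

\bibitem{Sei} A. Seidenberg, {\it Differential ideals in rings of finitely generated type}, Amer. J. Math. 89 (1967), 22--42.

\bibitem{Zor} E. Zorin, {\it Zero order estimates for analytic functions}, Int. J. Number Theory 9 (2013), 333--392.

\end{thebibliography}
\end{document}
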